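# Lens space surgeries on the Poincaré sphere by counting lattice points in a rectangle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Caudell proved that exactly two knots in the Poincaré sphere have half-integer lens space surgeries. We give a short proof, valid in every L-space homology sphere. It replaces his lattice embedding analysis by one inequality about the lattice points in a rectangle. The same inequality proves Caudell's theorem on integer surgeries and Rasmussen's conjecture on simple knots. No step uses a computer.

## 1. Results

Let $P$ be the Poincaré sphere, oriented as the boundary of the negative definite $E_8$ plumbing. Let $E\subset P$ be the exceptional fibre of order 3, and let $C$ be its two-strand cable of slope $7/2$.

The exterior of $E$ is Seifert fibred over a disc with two exceptional fibres, and its fibre slope is $10/3$. The slopes $7/2$ and $27/8$ have distance one from $10/3$. Hence $E(7/2)$ and $C(27/2)=E(27/8)$ are lens spaces [Go].

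**Theorem A.** *Suppose a knot $K$ in an L-space integer homology sphere $Y$ has a half-integer lens space surgery. Then $(Y,K)$ is homeomorphic to $(P,E)$, to $(P,C)$, or to a possibly trivial torus knot in $S^3$. In particular, up to isotopy, $E$ and $C$ are the only knots in $P$ with half-integer lens space surgeries.*

**Theorem B.** *If $K\subset P$ has a lens space surgery $K(p)$ with $p\ge 2g(K)$, then some Tange knot $T\subset P$ has $T(p)\cong K(p)$ and the same knot Floer homology as $K$.*

**Theorem C.** *Let $J$ be a Floer simple knot in a lens space of order $p\ge 2g(J)$. If an integer surgery on $J$ is a homology sphere, then $J$ is homologous to a Berge or Tange knot, up to homeomorphism of the lens space.*

**Previous work.** The case $Y=P$ of Theorem A is Caudell's main theorem [C, Theorem 1.1], and Theorem B is [C, Theorem 1.9]. His proofs are the only ones I know. They use Scaduto's theorem on definite fillings of $P$, correction terms, and Greene's structure theory of changemaker lattices [Gr]. They then classify 44 families of $E_8$-changemaker lattices, with several computer calculations.

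For simple knots, Theorem C is Rasmussen's conjecture [R, Conjecture 1], which he checked for $p\le10^5$. Greene [Gr] settled the case where the homology sphere is $S^3$. Tange [T2] obtained partial results.

**What is new.** Our proofs use no four-manifolds, correction terms or lattice embeddings. Theorem A is proved completely in §§2–4. As in [C], the Baker–Hedden theorem identifies the knots at the end. Sections 5 and 6 prove Theorems B and C. To my knowledge, Theorem C and the extension of Theorem A to all $Y$ are new.

## 2. Standard inputs

Let $L$ be a lens space of order $p\ge2$, and let $J\subset L$ be a knot of genus $g$ that generates $H_1(L)$. A generator of $H_1(L\setminus J)\cong\mathbb Z$ identifies $H_1(L)$ with $\mathbb Z/p$. The two Heegaard cores then represent units $\pm a,\pm b$.

A *frame* is a choice of representatives $0<a,b<p$. It is *reduced* if $a,b\le p/2$. Normalize the Alexander polynomial $\Delta(\tau)$ to be a polynomial with $\Delta(0)\neq0$ and $\Delta(1)=1$. Its degree is at most $2g$. Put $d=2g-1$.

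We use four known results.

**(I1)** [OS2, R, RR] If $p/n>0$ is an L-space surgery slope of a genus $g$ knot in an L-space homology sphere, then $p/n\ge 2g-1$. If the inequality is strict, the dual knot is *Floer simple*: its knot Floer homology has rank $p$.

**(I2)** [Ba, H] If $J$ is Floer simple and $p\ge4g-1$, then $J$ is the unique simple knot in its homology class.

**(I3)** [R, §3] The Euler characteristic of $\widehat{HFK}(J)$ is $\Delta(\tau)(1-\tau^p)/(1-\tau)$. So for Floer simple $J$,
$$\Delta(\tau)\frac{1-\tau^p}{1-\tau}=\sum_{x\in\mathbb Z/p}\tau^{H(x)},\qquad H(x)\equiv x \pmod p,\qquad 0\le H(x)\le p+d. \tag{1}$$

**(I4)** [Tu] The surgery formula for Reidemeister torsion gives
$$\Delta(\tau)\frac{(1-\tau^a)(1-\tau^b)}{1-\tau}\equiv\tau^u-\tau^v \pmod{\tau^p-1},\qquad v-u\equiv\pm[J]. \tag{2}$$

Differentiating (2) at $\tau=1$ gives $v-u\equiv ab\pmod p$. Thus $[J]=\pm ab$, and $(p;a,b)$ determines $(L,\pm[J])$ up to homeomorphism. If $J$ is dual to a $p/n$-surgery on a homology sphere, then $nab\equiv\pm1\pmod p$.

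## 3. The rectangle

Let $J$ be Floer simple and fix a frame. Define
$$\Gamma=\{(\alpha,\beta)\in\mathbb Z^2:\alpha b\equiv\beta a \bmod p\},\qquad \omega=(a,b),\qquad X=\Gamma\cap\big((0,a)\times(0,b)\big).$$
The lattice $\Gamma$ has index $p$. Its only points on the boundary of the rectangle are $0$ and $\omega$. Put
$$r=|X|+1,\qquad w=ab-rp,\qquad e=a+b+d-p .$$

The points of $X\cup\{0,\omega\}$ have distinct $\alpha$-coordinates and distinct $\beta$-coordinates. In particular $a,b\ge r$. Let $i(x),j(x)\in\{0,\dots,r\}$ be the ranks of $x$ in the $\alpha$-order and the $\beta$-order.

**Lemma 1.**

(a) *On $X\cup\{0,\omega\}$ we have $\alpha b-pi=\beta a-pj$. Call this function $\varphi$. It is injective, and $\varphi(x)+\varphi(\omega-x)=w$.*

(b) *For $x,x'\in X$ we have $|\varphi(x)-\varphi(x')|\le e$. Hence $|\varphi(x)+\varphi(x')-w|\le e$, with equality only if $x=x'$.*

(c) *$|a-b|-p-d\le w\le e$.*

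*Proof.* Let $A=\{u+\alpha b:0\le\alpha<a\}$ and $B=\{u+\beta a:0\le\beta<b\}$ in $\mathbb Z/p$. The polynomial $\Delta(\tau)(1-\tau^a)/(1-\tau)$ has value $a$ at $1$. By (2) it therefore reduces to $\sum_{x\in A}\tau^x$ modulo $\tau^p-1$. By (1) it equals $\sum_x(\tau^{H(x)}-\tau^{H(x-a)+a})/(1-\tau^p)$. Comparing coefficients, and doing the same for $b$, gives
$$H(x)-H(x-a)=a-p\,1_A(x),\qquad H(x)-H(x-b)=b-p\,1_B(x). \tag{3}$$
(For simple knots these recurrences are known; see [R, IST].)

For $(\alpha,\beta)\in X$, let $x=u+\alpha b=u+\beta a$. Summing (3) along the two progressions gives
$$H(x)-H(u)=\alpha b-pi=\beta a-pj.$$
Injectivity follows from $\varphi\equiv\alpha b \pmod p$. The last claim of (a) follows from the symmetry $x\mapsto\omega-x$ of $X$.

Since $x\in A$ and $x-a\in B$, we have $H(x-a-b)=H(x)+2p-a-b$. So (1) gives $0\le H(x)\le e$, which is the first part of (b). The second inequality follows by (a). Equality there requires $\varphi(x)$ and $\varphi(x')$ to be both maximal or both minimal.

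For (c), the same summation gives $H(v)-H(u)=w+p$. By (3),
$$H(u-b)=H(u)-b+p,\quad H(v-b)=H(v)-b,\quad H(v-a-b)=H(v)-a-b+p,$$
and likewise with $a,b$ exchanged. Thus $0\le H(u)\le d+\min(a,b)$ and $\max(a,b)\le H(v)\le d+a+b$. ∎

A *step* is the difference of two consecutive points of $X\cup\{0,\omega\}$ in the $\alpha$-order. We define *$\beta$-steps* likewise. Steps are primitive in $\Gamma$, and the first and last steps are equal. A step $s$ increases $\varphi$ by $\alpha(s)b-p$. By Lemma 1(a),
$$\det(x,\omega)=p\,(i(x)-j(x)). \tag{4}$$
When we count steps, we count distinct vectors.

**Lemma 2.** *Suppose there are exactly two steps $s,s'$, with $s$ first. Put $q=j(s)$ and $s-s'=(\xi,b-\eta)$. Then $(i,j)$ extends to a linear isomorphism from $\Gamma$ to $\{(i,j):j\equiv qi \bmod r\}$, and $X$ corresponds to the points with $0<i,j<r$. Moreover $q$ is a unit modulo $r$, and*
$$r\varphi=i\eta a+j\xi b,\qquad w=\xi b+\eta a,\qquad a\equiv(1-q)\xi,\quad qb\equiv(q-1)\eta \pmod r .$$

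*Proof.* Let the steps occur $m$ and $m'$ times, and put $\delta=\det(s,s')/p\neq0$. By (4) they change $j$ by $1-m'\delta$ and $1+m\delta$. The first change is positive, so $\delta<0$. The two changes differ by $r|\delta|$ and each has absolute value less than $r$, so $\delta=-1$.

Thus $s,s'$ is a basis of $\Gamma$, with images $(1,q)$ and $(1,q-r)$. Since $j$ takes every nonzero residue on $X$, $q$ is a unit. The vectors $(\xi,b-\eta)$ and $(a-\xi,\eta)$ have images $(0,r)$ and $(r,0)$, so their $\varphi$-values are $\xi b$ and $\eta a$. The congruences follow from $rs=(a-\xi,\eta)+q(\xi,b-\eta)$. ∎

## 4. Half-integer surgeries

**Proposition 3.** *Suppose $p$ is odd, $2d<p$, and $2ab\equiv\varepsilon=\pm1\pmod p$ in the reduced frame, with $a\le b$. Then either $2ab=p+\varepsilon$ and $\gcd(a,b)=1$, or $(p;a,b)$ is $(7;2,2)$ or $(27;4,10)$.*

*Proof.* We have
$$e\le a+b-(p+1)/2<b. \tag{5}$$
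Since $2w\equiv\varepsilon\pmod p$, Lemma 1(c) leaves two possibilities: $2w=\varepsilon-p$, or $2w=1-3p$ with $a=b$.

In the second case $X$ lies on the diagonal and $r=a$. Then $(2a-3)p=2a^2-1$, and $p>2a$ gives $(7;2,2)$.

So let $2w=\varepsilon-p$. If $r=1$, then $2ab=p+\varepsilon$, and $\gcd(a,b)=1$ because $X$ is empty.

Now let $r\ge2$. Let $s$ be the first step and $\alpha=\alpha(s)$. The bound $|2\varphi(s)-w|\le e$ and (5) give
$$2(\alpha-1)b\le p\le(\alpha+1)b .$$
As $p$ is odd and exceeds $2b$, we get $\alpha=2$ and $p\le3b$. Any other step $s'$ joins two points of $X$. Hence $|\alpha(s')b-p|\le e<b$, so $\alpha(s')\in\{2,3\}$. Steps have $|\beta|<p/2$, so a step is determined by its $\alpha$-coordinate.

Suppose a step with $\alpha(s')=3$ occurs. Then $e\ge1$, so $b\le(p-\varepsilon)/2<a+b$. Lemma 2, with $\xi=-1$, gives $(p-\varepsilon)/2=b-\eta a$. Hence $\eta=0$ and $2b\equiv\pm1\pmod p$. This forces $a=1$, contradicting $a\ge r$.

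So $s=(2,m)$ is the only step and $(a,b)=(2r,mr)$. Here $m$ is odd because $s$ is primitive, and $m\ge3$ because $a\le b$. The equation $2w=\varepsilon-p$ becomes
$$p=(2r+1)m+\frac{m-\varepsilon}{2r-1}.$$
The fraction is a positive even integer, so $m\ge4r-2+\varepsilon$ and $p\ge(2r+1)m+2$. Then (5) gives
$$0\le2e\le4r-3-m\le-1-\varepsilon .$$
Thus $e=0$ and $m=4r-3$. Since $\varphi$ is injective, $X$ is a single point. So $r=2$ and $m=5$, which gives $(27;4,10)$. ∎

**Proof of Theorem A.** Orient $Y$ so that the slope $p/2$ is positive. As $p$ is odd, (I1) gives $p\ge4g-1$. If $p=1$, then $K$ is trivial and $Y=S^3$. Otherwise the dual knot $J$ is simple by (I1) and (I2), and Proposition 3 applies.

The triple $(p;a,b)$ determines the simple knot $(L,J)$. It also determines the meridian of $K$, which is the only slope at distance 1 from the Seifert longitude and distance 2 from the meridian of $J$. So each triple comes from at most one pair $(Y,K)$, up to homeomorphism.

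The triples with $2ab=p\pm1$ come from the torus knots $T(a,b)\subset S^3$ [Mo]. The knots $E$ and $C$ lie in $P$, so they must realize the remaining two triples. Finally, every homeomorphism of $P$ is isotopic to the identity [BO]. ∎

## 5. The Berge and Tange lists

A pair $(p,k)$ denotes the simple knot with $a\equiv\pm k$ and $b\equiv\pm k^{-1}\pmod p$. We allow $k<0$. The Berge knots, which have $S^3$ surgeries, are as follows [Gr, §1.2].

- **I, II:** $p=hk\pm1$, where $\gcd(h,k)=1$, or $\gcd(h,k)=2$ and $h,k\ge4$.
- **III:** $p\equiv\pm(2k-1)\delta \pmod{k^2}$, where $(k+1)/\delta$ is an odd integer.
- **IV:** $p\equiv\pm(k+1)\delta \pmod{k^2}$, where $\delta\mid2k-1$.
- **V:** $p\equiv\pm(k+1)\delta \pmod{k^2}$, where $\delta\mid k+1$ and $\delta$ is odd.
- **VII, VIII:** $p\mid k^2+k\pm1$.
- **IX, X:** $11p=2k^2+k+1$, where $k\equiv2,3\pmod{11}$.

The Tange knots, which have $\pm P$ surgeries, are as follows, with $\ell\ne0$ [T1, T3].

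| | $p$ | $\pm k$ | | $p$ | $\pm k$ |
|---|---|---|---|---|---|
| T1 | $14\ell^2+7\ell+1$ | $7\ell+2$ | T11 | $69\ell^2+29\ell+3$ | $23\ell+5$ |
| T2 | $20\ell^2+15\ell+3$ | $5\ell+2$ | T12 | $85\ell^2+19\ell+1$ | $17\ell+2$ |
| T3 | $30\ell^2+9\ell+1$ | $6\ell+1$ | T13 | $85\ell^2+49\ell+7$ | $17\ell+5$ |
| T4 | $42\ell^2+23\ell+3$ | $7\ell+2$ | T14 | $99\ell^2+35\ell+3$ | $11\ell+2$ |
| T5 | $42\ell^2+47\ell+13$ | $7\ell+4$ | T15 | $99\ell^2+53\ell+7$ | $11\ell+3$ |
| T6 | $52\ell^2+15\ell+1$ | $13\ell+2$ | T16 | $120\ell^2+16\ell+1$ | $12\ell+1$ |
| T7 | $52\ell^2+63\ell+19$ | $13\ell+8$ | T17 | $120\ell^2+20\ell+1$ | $20\ell+2$ |
| T8 | $54\ell^2+15\ell+1$ | $27\ell+4$ | T18 | $120\ell^2+36\ell+3$ | $12\ell+2$ |
| T9 | $54\ell^2+39\ell+7$ | $27\ell+10$ | T19 | $120\ell^2+104\ell+22$ | $12\ell+5$ |
| T10 | $69\ell^2+17\ell+1$ | $23\ell+3$ | T20 | $191$ | $15$ |

**Theorem C implies Theorem B.** By (I1), Theorem C applies to the dual $J$ of $K$. So the simple knot $J'$ homologous to $J$ is on one of the lists. The knots $J$ and $J'$ have the same self-linking number, and the same Alexander polynomial [R, Theorem 2].

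Hence $K(p)\cong T(p)$ as oriented manifolds, where $T$ is the dual of $J'$ and lies in some $Y'\in\{S^3,P,-P\}$. The Casson–Walker surgery formula [W] gives $\lambda(Y')=\lambda(P)\ne0$. So $Y'=P$ and $T$ is a Tange knot. Finally, the knot Floer homology of a knot in $P$ with a positive L-space surgery is determined by its Alexander polynomial [OS1, R]. ∎

## 6. Proof of Theorem C

Now $d<p$, and every frame has $ab\equiv\varepsilon=\pm1\pmod p$. Put $S=a+b$, so that $e\le S-1$. The case $p=2$ is of type I, so let $p\ge3$.

By Lemma 1(c), the reduced frame has $w=\varepsilon$, or $w=\varepsilon-p$, or $w=1-2p$ with $a=b$. In the last case $r=a$ and $(a-2)p=a^2-1$. This gives $(p,a)=(8,3)$, which is T2 with $\ell=-1$.

Replacing $b$ by $p-b$ reflects $\Gamma$ and replaces $\alpha(X)$ by its complement in $\{1,\dots,a-1\}$. It therefore replaces $w$ by $-p-w$. So either the reduced frame has $w=\pm1$, or both $(a,p-b)$ and $(p-a,b)$ do.

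We repeatedly use the following fact: pairwise coprime integers $n_1,n_2,n_3\ge2$ with $\sum1/n_i>1$ are $2,3,5$ in some order.

### 6.1. A frame with $w=\varepsilon$ and at most two steps

If there is one step, then $r\mid w$. So $r=1$, which is type I.

Otherwise Lemma 2 gives $\xi b+\eta a=\varepsilon$, so $\xi\eta<0$. Put $z=|\xi|$ and $y=|\eta|$. These are coprime, and by symmetry we may assume $z\le y$. With $k=\varepsilon a\operatorname{sgn}\xi$, Lemma 2 gives
$$z(rp+\varepsilon)=yk^2+k,\qquad k\equiv\varepsilon(1-q)z,\quad yz(q-1)^2\equiv\varepsilon q\pmod r. \tag{6}$$
So $y,z,q,q-1$ are units modulo $r$, and $r$ is odd.

Let $M=\max_X|j-i|$. The $r-1$ values of $j-i$ are distinct and nonzero, so $2M\ge r-1$. We have
$$r(2\varphi-\varepsilon)=2(j-i)\xi b+(2i-r)\varepsilon,$$
so Lemma 1(b) gives $2Mzb<rS$. Symmetrically $2Mya<rS$. Therefore
$$1-\frac1r\le\frac{2M}r<\frac1y+\frac1z. \tag{7}$$

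If $z\ge2$, then $\{r,y,z\}=\{2,3,5\}$ and $z=2$. For $r=5$, (6) forces $q=4$, so $M=3$, violating (7). For $r=3$ we get $q=2$ and $\varepsilon=-1$. Since $a$ is odd, $k\equiv-1\pmod 6$, and (6) is T3.

Let $z=1$. If $y=1$, we have type VII or VIII. If $q\equiv2^{\pm1}$, then $y\equiv2\varepsilon\pmod r$, and $r$ divides $k+\varepsilon$ or $2k-\varepsilon$. Hence $p\equiv\varepsilon(2k-\varepsilon)(k+\varepsilon)/r\pmod{k^2}$, which is type III or IV.

We claim that the remaining possibilities are those below. Substitution in (6) gives the families in the last row. The bound $|k|\ge r$ excludes $\ell=0$, here and for T3.

| $(r,y)$ | (7,2) | (5,4) | (7,6) | (13,4) | (27,2) | (23,3) | (17,5) | (11,9) | (11,2) |
|---|---|---|---|---|---|---|---|---|---|
| $q$ | 6 | 4 | 3, 5 | 3, 9 | 5, 11 | 4, 6 | 3, 6 | 3, 4 | 3, 4 |
| $\varepsilon$ | − | − | + | + | + | + | + | + | − |
| family | T1 | T2 | T4, T5 | T6, T7 | T8, T9 | T10, T11 | T12, T13 | T14, T15 | IX, X |

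*Proof of the claim.* Choose $1<h<r$ with $h(1-q)\equiv1\pmod r$. Take the fraction of least denominator $\mu$ in the open interval $((h-1)/r,h/r)$. Then $\mu<r$, since the interval contains $(h-1)/(r-1)$.

Let $\nu/m<\nu'/n$ be its Farey parents, so that $\mu=m+n$ and $\gcd(m,n)=1$. They lie outside the closed interval. Hence $u=(h-1)m-\nu r$ and $c=\nu'r-hn$ are positive. Put $v=m+u$.

The lattice $j\equiv qi$ contains $(v,u)$ and $(c,c+n)$, and $r=vn+cm$. The difference of these two vectors has $i>0>j$ and $i-j=\mu$. Adding $(0,r)$ shows that $M\ge r-\mu$. Inverting $q$ preserves $M$ and the last congruence in (6), and it reflects the interval. So we may assume $m\le n$. Now (6) and (7) give
$$r=vn+cm,\qquad y(r-2m-2n)<r,\qquad ym^2\equiv\pm uv\pmod r.$$
Since $q\not\equiv2^{\pm1}$, we have $v\ge3$. Hence the odd number $r-2m-2n$ is positive, and $2\le y<r$.

- **$v=3$, $m=1$.** Here $3\nmid r$, $y\equiv\pm6$ and $y<3r/(r-4)$. So $(r,y)=(5,4)$ or $(7,6)$.

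- **$v=3$, $m=2$.** Here $3\nmid r$, $r\ge11$, $4y\equiv\pm3$ and $y<3r/(r-8)$. So $(r,y)$ is $(11,2)$, $(11,9)$, $(13,4)$, $(17,5)$ or $(19,4)$. The last has $n\le5$ and violates the displayed inequality.

- **$v\ge4$, $y\ge3$.** Here $r<3(m+n)$, so $v=4$, $c=1$ and $n<2m$. Thus $(m,n)$ is $(1,1)$, $(3,4)$ or $(3,5)$. The first gives $q=2$. The others force $y=3$, and only $r=23$ satisfies the congruence.

- **$v\ge4$, $y=2$.** Here $r<4(m+n)$, so $v\le6$. Also $\gcd(v,m)$ is odd. If $(v,m)=(6,3)$, then $c=1$ and $n=4$, so $r=27$ and $q=5$. Otherwise, listing the odd divisors $r\ge(v+1)m$ of $2m^2\pm uv$ gives
$$(v,m,r)=(4,1,5),(6,1,7),\ \ (4,1,7),(5,1,11),\ \ (5,1,9),(5,2,23),(5,4,27),(5,4,37).$$
The first two have $q=2$. The next two are in the table. The last four have no solution of $r=vn+cm<4(m+n)$ with $n\ge m$ and $c\ge1$. ∎

### 6.2. Three steps

Assume $X\neq\emptyset$. Let $s_1$ be the vector of $\Gamma$ with least $\alpha>0$ among those with $0<\beta<b$. Define $s_2$ likewise using $-b<\beta<0$, and put $s_3=s_1+s_2$. Define $t_1,t_2,t_3$ by exchanging the roles of the coordinates. Write $\alpha_l=\alpha(s_l)$ and $\beta_l=\beta(t_l)$.

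The three-gap theorem for return times [Sl] says the following.

- We have $\det(s_2,s_1)=p$ and $\beta(s_1-s_2)\ge b$.
- The step from $x$ is $s_1$ if $\beta(x+s_1)\le b$, is $s_2$ if $\beta(x+s_2)>0$, and is $s_3$ otherwise.

The symmetric statements hold for $\beta$-steps, with $\det(t_1,t_2)=p$.

Since $s_1,s_2$ is a basis of $\Gamma$, we have $\gcd(\alpha_1,\alpha_2)=1$. If $\alpha_1=\alpha_2$, then both equal 1 and $2b>p$. By Lemma 2 and symmetry, there are as many $\beta$-steps as steps.

**Lemma 4.** *If there are three steps, then $X$ contains the following points, which need not be distinct.*

| $x$ | $s_1$ | $t_1$ | $s_1-t_2$ | $t_1-s_2$ | $x_0=-s_2-t_2$ |
|---|---|---|---|---|---|
| $\varphi(x)$ | $\alpha_1b-p$ | $\beta_1a-p$ | $\alpha_1b-\beta_2a$ | $\beta_1a-\alpha_2b$ | $p-\alpha_2b-\beta_2a$ |

*The step from $x_0$ is $s_3$, and the $\beta$-step from $x_0$ is $t_3$.*

*Proof.* Let the step from $x$ be $s_3$. Both $x+s_2$ and $\omega-x-s_1$ have $0<\alpha<a$ and $\beta<0$. By the definition of $t_2$, both have $\beta\le-\beta_2$. Adding gives $\beta(s_1-s_2)\ge b+2\beta_2$.

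Thus $\beta(x_0+s_1)>b$ and $\beta(x_0+s_2)<0$, so $0<\beta(x_0)<b$. By symmetry $x_0\in X$, and its two steps are as stated. They lead to $s_1-t_2$ and $t_1-s_2$. These points lie in $X$ because the last step is $s_1$ and the last $\beta$-step is $t_1$.

Finally, the step from $t_1-s_2$ is $s_2$, and the $\beta$-step from $s_1-t_2$ is $t_2$. This gives the values of $\varphi$. ∎

### 6.3. A frame with $w=\varepsilon$ and three steps

By Lemma 1(b), $|\varphi(x)+\varphi(x')|\le S$ on $X$. Equality forces $x=x'$ and forces the sum to be $\varepsilon S$.

Suppose $\beta_1<\beta_2$. Then $\varphi(t_1)+\varphi(x_0)=(\beta_1-\beta_2)a-\alpha_2b\le-S$, so $t_1=x_0$. The step $s_2$ from $x_0+t_3=t_1-s_2$ to $x_0$ raises $i$ by one and lowers $j$ by one. So $\det(s_2,\omega)=2p$. The linear form $\det(s_2,\cdot)$ has positive coefficients, so it equals $p$ on all of $X$. This is impossible, since $x_0$ and $x_0+s_3$ both lie in $X$.

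Thus $\beta_1\ge\beta_2$, and likewise $\alpha_1\ge\alpha_2$. Suppose both inequalities are strict. Then
$$\varphi(s_1-t_2)+\varphi(t_1-s_2)=(\alpha_1-\alpha_2)b+(\beta_1-\beta_2)a\ge S.$$
So equality holds, $\varepsilon=1$, and $s_3=t_3=(m,m')$ with $m=2\alpha_2+1$ and $m'=2\beta_2+1$. By (4), $\omega=Ns_3$ for some $N$, and $\gcd(m,m')=1$.

Since $\det(s_3,s_1)=p=\det(s_3,t_2)$, we have $s_1-t_2=hs_3$ with $0<h<N$. Hence
$$\beta(s_1)=hm'+\beta_2,\qquad p=hmm'-(m+m')/2 .$$
From $\beta(s_1-s_2)\ge b$ we get $2h>N$. So $|\det(s_3,x)|<Nmm'<2p$ on $X$.

Thus $X$ consists of $N-1$ diagonal points, the points $s_1+ls_3$ with $0\le l<N-h$, and the images of the latter under $x\mapsto\omega-x$. Put $c=N-h$ and $c'=2h-N$. Then $r=4c+c'$, and $ab=rp+1$ becomes
$$(4c+c')(m+m')=2cc'mm'+2 .$$
Since $1/m+1/m'\le8/15$, this forces $c'=1$. Then $1/m+1/m'>2/5$, so we may take $m=3$, and $(2c-1)m'=12c+1$. The solutions are $(p;a,b)=(70;9,39)$ and $(100;27,63)$. These are T8 and T9 with $\ell=1$.

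In every other case, $\alpha_1=\alpha_2=1$ and $2b>p$, or $\beta_1=\beta_2=1$ and $2a>p$.

### 6.4. The remaining case

From now on we use the reduced frame, so $S<p$. By §§6.1 and 6.3 we may assume that $w=\varepsilon-p$. We may also assume that the frame $(a,p-b)$ has three steps, including a first step $(1,\theta)$ and a step $(1,\theta-p)$, where $b<\theta<p-b$.

The step $(1,\theta-p)$ ends at an interior point with $\beta<\theta-b$. Reflecting back to the reduced frame gives
$$(1,-\theta)\in\Gamma\quad\text{with}\quad b+\beta_2<\theta<p-b. \tag{8}$$
The symmetric statement follows from the frame $(p-a,b)$. In particular $a\neq b$ and $\alpha_1,\alpha_2,\beta_1,\beta_2\ge2$. Put $n=r-1\ge1$, so that $ab=np+\varepsilon$.

**(a) One step.** Here $\omega=r(m,m')$, with $m,m'\ge2$ coprime and $mm'\equiv\varepsilon\pmod n$. If $n=1$, this is type II.

Otherwise each step lowers $\varphi$ by $(rmm'-\varepsilon)/n$, and Lemma 1(b) gives $1/n+1/m+1/m'>1$. So $\{n,m,m'\}=\{2,3,5\}$, and $(p,\min(a,b))$ is $(43,12)$, $(53,8)$, $(68,9)$ or $(67,9)$. These lie in T1, T2, T4 and T14 respectively.

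**(b) Two steps and $q=r-1$.** Here $n\ge2$ and $\omega=2s+(n-1)s'$. Write $s'=(m,-m')$. By (4), $mb+m'a=2p$. Since $s'$ is primitive, $m$ and $m'$ are not both even.

Put $\xi'=a-nm$ and $\eta'=b-nm'$. These have the parities of $m$ and $m'$, and
$$\xi'b+\eta'a=2\varepsilon,\qquad n\varphi(s')=\varepsilon-\xi'b=\eta'a-\varepsilon .$$
So $\xi'\eta'<0$, and $z=|\xi'|$ and $y=|\eta'|$ are coprime. We may assume $z\le y$. The bound $(n-1)|\varphi(s')|\le S-1$ gives $1/n+1/y+1/z>1$. With $k=\varepsilon a\operatorname{sgn}\xi'$ we have $zb=|yk+2|$ and
$$z(np+\varepsilon)=yk^2+2k,\qquad yz\equiv-\varepsilon\pmod n,\qquad k\equiv\varepsilon(n+1)z\pmod{2n}.$$

- If $z=1$, then $p\equiv-\varepsilon(k-\varepsilon)^2/n\pmod{k^2}$ with $(k-\varepsilon)/n$ odd. This is type V.
- If $(n,z,y)=(2,3,5)$, then $k\equiv-1\pmod{12}$ for $\varepsilon=-1$, and $k\equiv5\pmod{12}$ for $\varepsilon=1$. These are T16 and T19.
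- If $(n,z,y)=(5,2,3)$ or $(3,2,5)$, then $\varepsilon=-1$ and $b$ is even, so $k\equiv-2\pmod{4n}$. These are T17 and T18.

As $|k|>n$, the value $\ell=0$ can occur only in T19. It gives $(22,5)$, the same knot as $(22,9)$ in T1.

The last two cases each produce three points of $X$, and we finish them together.

**(c) Two steps and $q\ne r-1$.** Put $z=-\xi$ and $y=-\eta$. Then $s'-s_1=(z,-b-y)$, and $Q:=zb+ya=p-\varepsilon$.

If $s'=s_3$, then $y<0$ and $\varphi(s')=\alpha_1b-ya-\varepsilon\ge S$, contradicting Lemma 1(b). So $s'=s_2$, and by symmetry the other $\beta$-step is $t_2$. Hence $z=\alpha_2-\alpha_1$ and $y=\beta_2-\beta_1$. Both are nonnegative by the three-gap theorem, nonzero by coprimality, and different from 1 by (8). So $y,z\ge2$.

Since $q\ne r-1$, Lemma 2 shows that $x=s_1$, $x'=t_1$ and $x''=\omega-x-x'$ lie in $X$. Put $F=2\varphi-w$, $\alpha=\alpha_1$ and $\beta=\beta_1$. Then
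$$F(x)=2\alpha b-Q-2\varepsilon,\qquad F(x')=2\beta a-Q-2\varepsilon. \tag{9c}$$

**(d) Three steps.** Now $|\varphi(x)+\varphi(x')+p|\le S$ on $X$, with the same equality condition as in §6.3. Applied to $t_1$ and $s_1-t_2$, this gives $\alpha_1b+(\beta_1-\beta_2)a\le S$. As $\beta_1\ne\beta_2$, we get $\beta_1<\beta_2$. Likewise $\alpha_1<\alpha_2$.

We claim that $s_1+t_1=\omega$. The points $\omega-s_1$ and $\omega-t_1$ are the last points of $X$ in the two orders, so $s_1+t_1$ lies in the closed rectangle. Suppose it lies in $X$. Then $\varphi(s_1+t_1)=\alpha_1b+\beta_1a-2p$, and
$$\varphi(s_1+t_1)+\varphi(x_0)+p=(\alpha_1-\alpha_2)b+(\beta_1-\beta_2)a\le-S.$$
So equality holds. Thus $x_0=s_1+t_1$, $t_3=-s_3$, $\alpha_3=2\alpha_1+1$ and $\varepsilon=-1$. Also $\varphi(x_0)=-(p+S)/2$ is the minimum of $\varphi$ on $X$.

The two expressions for $\varphi(x_0)$ give $\det(s_3,\omega)=\alpha_3b+\beta_3a=3p$. So $X$ lies on two lines parallel to $s_3$, through $t_1$ and $x_0$. The point $t_1$ is the last on its line, because $t_1+s_3=-t_2$. Hence every step within $X$ from $x_0$ onward is $s_3$, and raises $\varphi$ by $f=\alpha_3b-p>0$.

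Therefore $\varphi(x_0)+f\le\varphi(\omega-s_1)=-1-\alpha_1b$. This says $3(\alpha_3b-p)<S+b$. Symmetrically $3(\beta_3a-p)<S+a$. Adding gives $p<S$, a contradiction. This proves the claim.

Put $z=\alpha_1$ and $y=\beta_1$. By Lemma 1(a), $Q:=zb+ya=p+\varepsilon$. By Lemma 4 and the symmetry of $X$, the points $x=s_3$, $x'=t_3$ and $x''=x_0=\omega-x-x'$ lie in $X$. Put $F=w-2\varphi$, $\alpha=\alpha_3>2z$ and $\beta=\beta_3>2y$. Then
$$F(x)=3Q-2\alpha b-2\varepsilon,\qquad F(x')=3Q-2\beta a-2\varepsilon. \tag{9d}$$

**Conclusion of (c) and (d).** In both cases $y,z\ge2$, $\gcd(\alpha,z)=\gcd(\beta,y)=1$, and
$$F(x)+F(x')+F(x'')=Q,\qquad F\le S-1\ \text{ on } X .$$
Thus $Q<3S$, so $\min(y,z)=2$. By symmetry we may assume $z=2$, and also $a<b$ if $y=2$. Then $\alpha$ is odd, and
$$(y-3)a<b,\qquad F(x),F(x')>(y-2)a,\qquad F(x)+F(x')>b+(y-1)a. \tag{10}$$

*First, $a<b$.* By (10), only $y=3$ needs proof. In (c), $F(x')>a$ and coprimality give $\beta\ge4$, and then $F(x')<S$ gives $4a<3b+2$. In (d), $\beta\ge7$ and $F(x')>a$ give $6a<6b+2$. As $a\ne b$, the claim follows. Consequently $(y+1)a<5b$.

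*Next, $\alpha=3$ in (c) and $\alpha=5$ in (d).* In (c), $F(x)<S$ gives $(2\alpha-3)b\le(y+1)a+1\le5b$, so $\alpha=3$.

In (d), $F(x)>(y-2)a$ gives $(\alpha-3)b\le(y+1)a$, so $\alpha$ is 5 or 7. If $\alpha=7$, then $y=4$, $b\le5a/4$ and $\beta\ge9$. This gives $2a<F(x')\le3a/2+2$, which is impossible because $a>\alpha$.

*Finally,* put $\kappa=y+1-\beta$ in (c) and $\kappa=\beta-3y+1$ in (d). In both cases
$$F(x)+F(x')=2S-2\kappa a-4\varepsilon .$$
Hence $\kappa\ge0$. Also $\kappa\neq1$, because $y\nmid\beta$.

If $\kappa\ge2$, then (10) gives $b>(y-3+2\kappa)a-4$. In (c), this contradicts $3b\le(y+1)a+1$. In (d), $F(x')<S$ gives $5b<(3y-1+2\kappa)a+2$. So $(2y+8\kappa-14)a<22$, contradicting $a>5$.

So $\kappa=0$. Then $\varepsilon=1$ and $|\varphi(x)-\varphi(x')|\le1$. A difference of $\pm1$ would give $\alpha(x-x')\equiv\pm a\pmod p$, which is impossible as $a<p/2$. Hence $x=x'$.

In (c) this means $q=1$, so there is only one step, a contradiction.

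In (d) we get $s_3=t_3=(5,3y-1)$, and (9d) shows that this vector is parallel to $\omega$. So $\omega=Ns_3$, with $N\ge3$ since $x''\in X$. Also $p=Q-1=(11y-2)N-1$.

Now $p$ divides $ab-Q$ and is prime to $N$, so it divides $(15y-5)N-11y+2$. This number lies strictly between $0$ and $2p$, so it equals $p$. That is, $(4y-3)N=11y-3$. The only solution with $y\ge2$ and $N\ge3$ is $y=6$, $N=3$. It gives $(p,a)=(191,15)$, which is T20. ∎
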